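\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bc}{\bar{c}}
\DeclareMathOperator{\spann}{span}

\begin{document}
\title[Stability of solitons in $L^2$]{Stability of solitons in $L^2$\\ for the Zakharov--Kuznetsov and generalized KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Zakharov--Kuznetsov equation is globally well-posed in $L^2(\R^2)$ and $L^2(\R^3)$, but stability of its solitons has been known only in the energy space. We prove that solitons, and ordered sums of well separated solitons, are orbitally and asymptotically stable under perturbations that are merely small in $L^2$. We prove the same for the quartic KdV equation. The proof uses neither integrability nor numerical computation.
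\end{abstract}
\maketitle

\section{Introduction}
The equation
\begin{equation}\label{eq:ZK}
\pd_tu+\pd_x(\Delta u+u^p)=0\,,\qquad z=(x,y)\in\R\times\R^{d-1}\,,
\end{equation}
is the generalized KdV equation if $d=1$. If $p=2$ and $d=2,3$, it is the Zakharov--Kuznetsov (ZK) equation, a model for ion-acoustic waves in a magnetized plasma \cite{ZK}. We treat all integers $p\ge2$ in the $L^2$-subcritical range $p<1+4/d$, that is,
\begin{equation}\label{eq:dp}
(d,p)\in\{(1,2),\,(1,3),\,(1,4),\,(2,2),\,(3,2)\}\,.
\end{equation}

In these cases \eqref{eq:ZK} is globally well-posed in $L^2$. More precisely, Schwartz data give solutions in $C(\R;H^s)$ for every $s$, and the solution map extends continuously from $L^2$ to $C([0,T];L^2)$ for every $T$. See \cite{Bo,HKV,Gr,Ki,HK}, in the order of \eqref{eq:dp}. By a solution we always mean one given by this extension.

Let $Q$ be the positive radial solution of $\Delta Q-Q+Q^p=0$ in $H^1(\R^d)$, and let
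$$Q_c(z)=c^{1/(p-1)}Q(\sqrt c\,z)\,,\qquad c>0\,.$$
The function $Q_c(x-ct,y)$ solves \eqref{eq:ZK} and is called a soliton.

We first recall what is known in the energy space $H^1$. Orbital stability follows from the conservation of mass and energy; see \cite{dB} for ZK. For $d=1$, asymptotic stability was proved by Pego and Weinstein \cite{PW} for exponentially localized perturbations and by Martel and Merle \cite{MM} in $H^1$. Sums of solitons were treated by Martel, Merle and Tsai \cite{MMT}. For ZK, asymptotic stability in $H^1$ is due to C\^ote, Mu\~noz, Pilod and Simpson \cite{CMPS} for $d=2$ and to Farah, Holmer, Roudenko and Yang \cite{FHRY} for $d=3$. For sums of solitons see \cite{CMPS} and Pilod and Valet \cite{PV}. These results on ZK rest on spectral properties that are checked numerically; see also \cite{HR}.

For a perturbation in $L^2$ the energy is not defined, and the variational argument is lost. The available results concern mostly integrable equations. Merle and Vega \cite{MV} proved $L^2$-stability of the KdV soliton through the Miura transformation. Multi-solitons and rougher data for KdV and modified KdV are treated in \cite{AMV,BK,KV,KT}, and the Benjamin--Ono equation in \cite{BKV}. For the quartic equation, Tao \cite{Tao} and Koch and Marzuola \cite{KM} proved stability under a smallness condition at the critical regularity $\dot H^{-1/6}$, which does not follow from smallness in $L^2$. To our knowledge, stability in $L^2$ has remained open in the three non-integrable cases $(1,4)$, $(2,2)$ and $(3,2)$.

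In this paper we settle these cases. Let $e_1=(1,0,\dots,0)$ and
$$\Omega(t)=\{(x,y)\mid x+\theta|y|>\beta t\}\,.$$

\begin{theorem}\label{thm:one}
Assume \eqref{eq:dp}, and let $c_0>0$, $\beta>0$ and $0\le\theta<\sqrt3$. There are positive constants $\eps_0$ and $C$ with the following property. If $u$ is a solution of \eqref{eq:ZK} with $u(0)=Q_{c_0}+v_0$ and $\|v_0\|_{L^2}<\eps_0$, then there are $c_+>0$ and $\rho\in C^1([0,\infty);\R^d)$ such that
\begin{gather*}
\|u(t)-Q_{c_0}(\cdot-\rho(t))\|_{L^2(\R^d)}+|\dot\rho(t)-c_0e_1|+|c_+-c_0|\le C\|v_0\|_{L^2}\quad\text{for $t\ge0$,}\\
\lim_{t\to\infty}\dot\rho(t)=c_+e_1\,,\qquad
\lim_{t\to\infty}\|u(t)-Q_{c_+}(\cdot-\rho(t))\|_{L^2(\Omega(t))}=0\,.
\end{gather*}
\end{theorem}

\begin{theorem}\label{thm:N}
Assume \eqref{eq:dp}, and let $0<\bc_1<\dots<\bc_N$, $\beta>0$, $0\le\theta<\sqrt3$ and $a=\sqrt{\bc_1}/20$. There are positive constants $\eps_0$ and $C$ with the following property. Let $u$ be a solution of \eqref{eq:ZK} with
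$$u(0)=\sum_{j=1}^NQ_{\bc_j}(\cdot-\bar\rho_j)+v_0\,,\qquad (\bar\rho_{j+1}-\bar\rho_j)\cdot e_1\ge R\quad(1\le j<N)\,,$$
and suppose that $\eps:=\|v_0\|_{L^2}+e^{-aR}<\eps_0$. Then there are $c_j^+>0$ and $\rho_j\in C^1([0,\infty);\R^d)$ such that
\begin{gather}
\label{OS}
\Bigl\|u(t)-\sum_jQ_{\bc_j}(\cdot-\rho_j(t))\Bigr\|_{L^2(\R^d)}+\sum_j\bigl(|\dot\rho_j(t)-\bc_je_1|+|c_j^+-\bc_j|\bigr)\le C\eps\quad\text{for $t\ge0$,}\\
\label{AS}
\lim_{t\to\infty}\dot\rho_j(t)=c_j^+e_1\,,\qquad
\lim_{t\to\infty}\Bigl\|u(t)-\sum_jQ_{c_j^+}(\cdot-\rho_j(t))\Bigr\|_{L^2(\Omega(t))}=0\,.
\end{gather}
\end{theorem}

Theorem~\ref{thm:one} is the case $N=1$, $R=\infty$ of Theorem~\ref{thm:N}.

\begin{remark}
The constants do not depend on $\|\nabla v_0\|_{L^2}$. The theorems therefore go beyond the $H^1$ theory even for smooth data, since the perturbation may carry an arbitrarily large energy.
\end{remark}

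\begin{remark}
We do not use the numerical parts of \cite{CMPS,FHRY}. The spectral fact that we need is proved in Section~\ref{sec:linear} and Appendix~\ref{sec:app}.
\end{remark}

We now describe the method. It comes from Mizumachi's work \cite{Mi2} on line solitons of the KP-II equation, which builds on \cite{Mi1}. There the perturbation is written as $v=v_1+v_2$. The part $v_1$ is a small free solution. It is not localized, but the soliton outruns it, so that a virial identity makes its local norm square integrable in time. The part $v_2$ decays exponentially in front of the soliton. It carries the orthogonality conditions and is estimated by linear stability in a weighted space. Mizumachi and Tzvetkov \cite{MT} used this splitting to give a second proof of the theorem of Merle and Vega.

If $v_1$ is an exact solution, then the equation for $v_2$ contains $\pd_x(v_1^{p-1}v_2)$, and this term is hard to control when $v_1$ is only bounded in $L^2$. In \cite{Mi2} it is handled by an $L^3$ bound on $v_1$, which requires further assumptions on the data. For ZK in $\R^3$ the term costs $5/2$ derivatives, while the weighted linear flow gains only two.

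We therefore split differently. We let $v_2$ solve a \emph{linear} equation with time independent coefficients, driven by $v_1$ near the soliton, and we leave the whole nonlinearity in the equation for $v_1$. Then $v_2$ is bounded in $H^1$, although the data are only in $L^2$. In the virial identity for $v_1$ we write $v_1\pd_x(v^p)=v\pd_x(v^p)-v_2\pd_x(v^p)$. The first term is a derivative. In the second one, the derivative can be moved to $v_2$, and what remains is controlled by local smoothing because $p$ is subcritical. For $N$ solitons we make one splitting for each soliton. As in \cite{MMT}, the estimates are triangular, since radiation passes from the faster solitons to the slower ones. A different combination of virial and smoothing estimates, for the BBM equation, can be found in \cite{CDM}.

The linear estimate requires that the linearized operator have no nonzero imaginary eigenvalue. We use the dual virial identity of Martel \cite{Ma}, with the weight $x$ of \cite{CMPS,FHRY} when $d\ge2$. We reduce its positivity to one inequality between moments of $Q$, which we derive from Pohozaev identities.

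Section~\ref{sec:pre} collects preliminary facts, and Section~\ref{sec:linear} proves linear stability. In Section~\ref{sec:decomp} we construct the decomposition and the modulation parameters. Sections~\ref{sec:v2} and \ref{sec:v1} estimate $v_2$ and $v_1$, and Section~\ref{sec:L2} estimates the $L^2$-norm and the speeds. Theorem~\ref{thm:N} is proved in Section~\ref{sec:proof}.

We write $\|\cdot\|$ for the norm of $L^2(\R^d)$, $\la f,g\ra=\int f\bar g$ and $f^\rho=f(\cdot-\rho)$. The Fourier variable is $\zeta=(\xi,\eta)$. When $d=1$, the variables $y$ and $\eta$ are absent. The notation $A\lesssim B$ means $A\le CB$, and $A\simeq B$ means $A\lesssim B\lesssim A$.

\section{Preliminaries}\label{sec:pre}
The function $Q$ is smooth and radially decreasing, and $Q$ and its derivatives are $O(e^{-|z|})$. Let
$$V_c=pQ_c^{p-1}\,,\qquad L_c=-\Delta+c-V_c\,.$$
Then $L_c\pd_cQ_c=-Q_c$, and $\la\pd_cQ_c,Q_c\ra>0$ by \eqref{eq:dp} and scaling. By \cite{We,Kw}, the operator $L_c$ on $L^2$ satisfies
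\begin{equation}\label{eq:Wei}
\ker L_c=\spann\{\pd_1Q_c,\dots,\pd_dQ_c\}\,,\qquad
\la L_cf,f\ra\ge0\quad\text{if $f\in H^1$ and $\la f,Q_c\ra=0$.}
\end{equation}
Equality holds only for $f\in\ker L_c$. Indeed, equality implies $L_cf=\alpha Q_c$, so that $f+\alpha\pd_cQ_c\in\ker L_c$, and then $\la f,Q_c\ra=0$ gives $\alpha=0$.

For $0<a<\sqrt c/2$, let $X^s$ be the space with norm $\|f\|_{X^s}=\|e^{ax}f\|_{H^s}$, and let $X=X^0$. Put
$$\mL_c^0=\pd_x(c-\Delta)\,,\qquad \mL_c=\pd_xL_c\,.$$
The operator $e^{ax}\mL_c^0e^{-ax}$ is a Fourier multiplier whose symbol has real part
\begin{equation}\label{eq:symbol}
-a(c-a^2+3\xi^2+|\eta|^2)\simeq-(1+|\zeta|^2)\,.
\end{equation}
Hence $e^{t\mL_c^0}$ is a contraction on $X^s$ and maps $X$ to $X^1$ with norm $O(t^{-1/2})$. It follows that $\mL_c$, with the domain of $\mL_c^0$, generates a $C^0$-semigroup on $X$. Moreover,
\begin{equation}\label{eq:res0}
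\sup_{\Re\lambda\ge0}\|(\lambda-\mL_c^0)^{-1}\|_{X^s\to X^{s+2}}<\infty\,.
\end{equation}
On $X\cap L^2$, the semigroup $e^{t\mL_c^0}$ coincides with the unitary group on $L^2$. This is seen by a shift of contour for $C_0^\infty$ data and by density.

\begin{claim}\label{cl:GN}
Let $W>0$ be a function of one linear coordinate on $\R^d$ such that $|\nabla W|\lesssim W$. Then
\begin{equation}\label{eq:GN}
\|W^2f^p\|\lesssim\|f\|^{p-2}\|Wf\|_{H^1}^2\,.
\end{equation}
If $d=1$ and $q=2,3$, then $\|Wf^q\|\lesssim\|f\|^{q-1}\|Wf\|_{H^1}$.
\end{claim}
\begin{proof}
Divide $\R^d$ into slabs $S$ of unit width on which $W$ is comparable to a constant. The Gagliardo--Nirenberg inequality gives
$$\|f^q\|_{L^2(S)}\lesssim\|f\|_{L^2(S)}^{q-\kappa}\|f\|_{H^1(S)}^{\kappa}\,,\qquad\kappa=d(q-1)/2\,.$$
We may increase $\kappa$ to $2$ if $q=p$, and to $1$ if $d=1$ and $q\le3$. Multiply by the weight, square, and sum over $S$.
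\end{proof}

\section{Linear stability in the exponentially weighted space}\label{sec:linear}
For $m=(\gamma,\mu)\in\R\times\R^d$, let $\ell_c(m)=\mu\cdot\nabla Q_c-\gamma\,\pd_cQ_c$. This section is devoted to the following result.

\begin{proposition}\label{prop:linear}
Assume \eqref{eq:dp} and $0<a<\sqrt c/2$. Then $0$ is an isolated eigenvalue of $\mL_c$ on $X$. Its spectral projection $P_c$ extends to a bounded operator on $X^{-1}$ and maps real functions onto $\{\ell_c(m)\mid m\in\R^{1+d}\}$. If $\pd_tw=\mL_cw+(I-P_c)g$ and $w(0)=0$, then
\begin{equation}\label{eq:linear}
\|w\|_{L^2(0,T;X^2)}\le C\|g\|_{L^2(0,T;X)}\,,
\end{equation}
where $C$ does not depend on $T$.
\end{proposition}

By scaling we take $c=1$. We drop the subscript $c$ and write $\Lambda Q=\pd_cQ_c|_{c=1}$. The first step follows Agmon's argument for Schr\"odinger operators \cite{Ag}.

\begin{lemma}\label{lem:Schwartz}
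If $f\in X$ is an eigenfunction of $\mL$ with eigenvalue $\lambda\ne0$ and $\Re\lambda\ge0$, then $f$ is a Schwartz function.
\end{lemma}
\begin{proof}
Let $g=Vf$, so that $f=-(\lambda-\mL^0)^{-1}\pd_xg$. By iterating \eqref{eq:res0} we get $f\in X^s$ for all $s$. Hence $g$ is a Schwartz function and $e^{\pm ax}g\in L^2$. For $\kappa>0$ let $f_\kappa=-(\lambda+\kappa-\mL^0)^{-1}\pd_xg$. Then $f_\kappa\to f$ in $X$ as $\kappa\downarrow0$. Since the resolvent is the Laplace transform of the semigroup,
$$\hat f_\kappa(\zeta)=\frac{-i\xi\,\hat g(\zeta)}{\lambda+\kappa-ih(\zeta)}\,,\qquad h(\zeta)=\xi(1+|\zeta|^2)\,.$$
This proves the lemma if $\Re\lambda>0$.

Let $\lambda=i\tau$ with $\tau\in\R\setminus\{0\}$. As $\pd_\xi h\ge1$, the equation $h(\xi,\eta)=\tau$ has exactly one real root $\xi=\xi_\tau(\eta)$. It has the sign of $\tau$, it is bounded, and its derivatives grow at most polynomially. Since $\la f,g\ra=\int V|f|^2$ is real,
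$$0=-\lim_{\kappa\downarrow0}\Im\la f_\kappa,g\ra=\lim_{\kappa\downarrow0}\int\frac{\kappa\,\xi\,|\hat g|^2}{\kappa^2+(\tau-h)^2}\,d\zeta
=\pi\int\frac{\xi|\hat g|^2}{\pd_\xi h}\bigg|_{\xi=\xi_\tau(\eta)}d\eta\,.$$
Thus $\hat g$ vanishes on $\{\xi=\xi_\tau(\eta)\}$, and so $\hat g/(\xi-\xi_\tau)$ is a Schwartz function. We have
$$h-\tau=(\xi-\xi_\tau)(1+|\eta|^2+\xi^2+\xi\xi_\tau+\xi_\tau^2)\,,$$
and the last factor is at least $1$. By dominated convergence, $\hat f_\kappa$ tends in $L^2$ to the Schwartz function $\xi\hat g/(h-\tau)$.
\end{proof}

For ZK we need the following inequality, which is proved in Appendix~\ref{sec:app}.

\begin{claim}\label{cl:moment}
Let $p=2$ and $d=2,3$. With $r=|z|$, put
$$G(r)=\int_r^\infty sQ(s)\,ds\,,\qquad A=Q^2-Q\,,\qquad B=G-2Q\,.$$
Then $\|A\|\,\|B\|+\la A,B\ra<2\|Q\|^2$.
\end{claim}

\begin{lemma}\label{lem:noev}
The operator $\mL$ on $X$ has no eigenvalue $\lambda\ne0$ with $\Re\lambda\ge0$.
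\end{lemma}
\begin{proof}
Let $f$ be an eigenfunction for such a $\lambda$, and let $w=Lf$. Both are Schwartz functions, and
$$w_x=\lambda f\,,\qquad Lw_x=\lambda w\,,\qquad\la w,Q_x\ra=0\,.$$
In particular $w\ne0$ and $\la f,Q\ra=0$. Since $\lambda\la f,Lf\ra=\la w_x,w\ra$ is purely imaginary, $\Re\lambda>0$ would give $\la Lf,f\ra=0$, and hence $w=0$ by the equality case of \eqref{eq:Wei}. So $\lambda=i\tau$ with $\tau$ real. Since $LQ_x=0$ and $\tau\ne0$, it is enough to show that $w$ is a multiple of $Q$.

For a real weight $\phi(x)$ and a Schwartz function $h$, integration by parts gives $-2\Re\la Lh_x,\phi h\ra=\mB_\phi(h)$, where
$$\mB_\phi(h)=\int\phi'\bigl(3|h_x|^2+|\nabla_yh|^2\bigr)+\bigl(\phi'-\phi'''-(\phi V)_x\bigr)|h|^2\,.$$

Let $d=1$. Following \cite{Ma}, take $\phi=-Q'/Q=\tanh\frac{p-1}2x$. The operator associated with $\mB_\phi$ is $\pd_xL\phi-\phi L\pd_x$, and it annihilates $Q$. Therefore $\mB_\phi(h)=3\int\phi'|h_x+\phi h|^2$. Since $Lw_x=i\tau w$, we have $\mB_\phi(w)=0$, and $w$ is a multiple of $Q$.

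Let $p=2$ and $d=2,3$. Take $\phi=x$, and write $w=h+\alpha Q$ with $\la h,Q\ra=0$. By \eqref{eq:Wei} and $xV_x\le0$,
\begin{equation}\label{eq:Blow}
\mB_x(h)=\la Lh,h\ra+2\|h_x\|^2-\int xV_x|h|^2\ge2\|h_x\|^2\,.
\end{equation}
On the other hand, $Lh_x=i\tau h+i\tau\alpha Q$. Pairing this with $Q$ and using $LQ=-Q^2$, we find $i\tau\alpha\|Q\|^2=-\la h_x,Q^2\ra$. Moreover $\la h,xQ\ra=\la h_x,G\ra$, because $G_x=-xQ$. Finally $\la h_x,Q\ra=-\la w-\alpha Q,Q_x\ra=0$. Hence
$$\mB_x(h)=-2\Re\bigl(i\tau\alpha\,\overline{\la h,xQ\ra}\bigr)
=\frac{2}{\|Q\|^2}\Re\bigl(\la h_x,A\ra\overline{\la h_x,B\ra}\bigr)\,.$$
With $s=\|B\|/\|A\|$,
$$\Re\bigl(\la h_x,A\ra\overline{\la h_x,B\ra}\bigr)\le\frac{|\la h_x,sA+B\ra|^2}{4s}\le\frac{\|A\|\,\|B\|+\la A,B\ra}{2}\,\|h_x\|^2\,.$$
By \eqref{eq:Blow} and Claim~\ref{cl:moment}, this forces $h_x=0$. Thus $h=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
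We have
$$\lambda-\mL=(\lambda-\mL^0)(I+\mK(\lambda))\,,\qquad\mK(\lambda)=(\lambda-\mL^0)^{-1}\pd_xV\,.$$
By \eqref{eq:symbol} and the decay of $V$, the operator $\mK(\lambda)$ is compact on $X$ and analytic for $\Re\lambda>-a(1-a^2)$. Its norm tends to $0$ as $|\lambda|\to\infty$ with $\Re\lambda\ge0$. Indeed, the multiplier $(\lambda-\mL^0)^{-1}\pd_x$ is $O((1+|\zeta|)^{-1})$ uniformly in $\lambda$, and it tends to $0$ uniformly for bounded $\zeta$. By the analytic Fredholm theorem, $(\lambda-\mL)^{-1}$ is meromorphic, and its poles are eigenvalues of finite multiplicity. By Lemma~\ref{lem:noev}, the only pole with $\Re\lambda\ge0$ is $0$. The factorization and the contour integral for $P$ show that $P$ is bounded from $X^{-1}$ to $X$.

Let $\mathcal N=\spann\{\Lambda Q,\pd_1Q,\dots,\pd_dQ\}$. Then $\mL^2\mathcal N=\{0\}$. To see that $\mathcal N$ is the whole generalized kernel, we show that $\mL f\in\mathcal N$ implies $f\in\mathcal N$. Let
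$$\mL f=\alpha\Lambda Q+b_1Q_x+\psi\,,\qquad\psi=b'\cdot\nabla_yQ\,,$$
where we may assume that everything is real. Pairing with $Q$ gives $\alpha=0$. Therefore $Lf=b_1Q-\int_x^\infty\psi$. Pairing this with $\psi\in\ker L$ gives $\int(\int\psi\,dx)^2dy=0$, whence $b'=0$. So $f_1=f+b_1\Lambda Q$ satisfies $Lf_1=0$. Then $f_1=(1-\Delta)^{-1}(Vf_1)\in H^2$, and $f_1\in\mathcal N$ by \eqref{eq:Wei}.

It follows that $(\lambda-\mL)^{-1}(I-P)$ is analytic and bounded on $X$ for $\Re\lambda\ge0$. We insert this into
$$(\lambda-\mL)^{-1}=(\lambda-\mL^0)^{-1}\bigl(I-\pd_xV(\lambda-\mL)^{-1}\bigr)$$
twice and use \eqref{eq:res0}. This shows that $(\lambda-\mL)^{-1}(I-P)$ is uniformly bounded from $X$ to $X^2$. Extend $g$ by zero for $t>T$. Then \eqref{eq:linear} follows by the Laplace transform and the Paley--Wiener theorem.
\end{proof}

\section{Decomposition of the perturbed solitons}\label{sec:decomp}
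In Sections~\ref{sec:decomp}--\ref{sec:L2}, $u$ is as in Theorem~\ref{thm:N} and $v_0$ is a Schwartz function. Implicit constants depend only on $d$, $p$ and $\bc_1,\dots,\bc_N$ unless we say otherwise. Our choice of $a$ ensures that $Q_c$, $\pd_cQ_c$, $\pd_c^2Q_c$ and their derivatives in $z$ are $O(e^{-12a|z|})$ for $c\in[\bc_1/2,2\bc_N]$.

Given functions $c_j(t)$ and $\rho_j(t)=(x_j(t),y_j(t))$, we write
$$u=\sum_jU_j+v\,,\qquad U_j=Q_{c_j}^{\rho_j}\,,\qquad m_j=(\dot c_j,\ \dot\rho_j-c_je_1)\,,\qquad\ell_j=\ell_{c_j}(m_j)^{\rho_j}\,.$$
Then $\pd_tU_j=-c_j\pd_xU_j-\ell_j$, and
\begin{equation}\label{eq:v}
\pd_tv+\pd_x(\Delta v+v^p)=\sum_kS_k\,,\qquad S_k=\ell_k-\pd_xF_k\,.
\end{equation}
Here, with $U_{<k}=\sum_{i<k}U_i$,
$$F_k=(U_k+U_{<k}+v)^p-(U_{<k}+v)^p-U_k^p=\sum_{q=1}^{p-1}\binom pqU_k^{p-q}(v+U_{<k})^q\,.$$

We determine the parameters, together with auxiliary functions $w_j(t,z)$, by the system
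\begin{gather}
\label{eq:w}
\pd_tw_j=\mL^0_{\bc_j}w_j-\pd_x\bigl(V_{\bc_j}v^{-\rho_j}\bigr)+\ell_{\bc_j}(m_j)\,,\\
\label{eq:mod}
\ell_{\bc_j}(m_j)=P_{\bc_j}\pd_x\bigl(V_{\bc_j}(v^{-\rho_j}-w_j)\bigr)\,,
\end{gather}
with $w_j(0)=0$, $c_j(0)=\bc_j$ and $\rho_j(0)=\bar\rho_j$. Equation \eqref{eq:mod} is the modulation equation. It gives $m_j$ as a bounded linear functional of $V_{\bc_j}(v^{-\rho_j}-w_j)\in X$.

Since $u\in C(\R;H^2)$, the terms $m_j$ and $\pd_x(V_{\bc_j}v^{-\rho_j})\in X$ are Lipschitz functions of the unknowns $(c_k,\rho_k,w_k)\in\R^{1+d}\times X$. The Lipschitz constants are uniform when $t$ is bounded and the $c_k$ lie in a compact subset of $(0,\infty)$. By the contraction principle, the system has a unique solution, which continues as long as the $c_k$ stay in such a set. The functions $c_j$ and $\rho_j$ are $C^1$. By Duhamel's formula for \eqref{eq:w}, $w_j$ is $C^1$ in time with values in $H^s\cap X^s$ for every $s$. This justifies the computations below.

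For each $j$ we split $v$ as
$$v=v_{1,j}+v_{2,j}\,,\qquad v_{2,j}=w_j^{\rho_j}\,.$$
Let $\bar V_j=V_{\bc_j}^{\rho_j}$ and $\bar\ell_j=\ell_{\bc_j}(m_j)^{\rho_j}$. From \eqref{eq:v}--\eqref{eq:mod} we obtain
\begin{gather}
\label{eq:v2}
\pd_tw_j=\mL_{\bc_j}w_j-(I-P_{\bc_j})\pd_x\bigl(V_{\bc_j}v_{1,j}^{-\rho_j}\bigr)\,,\\
\label{eq:v1}
\pd_tv_{1,j}+\pd_x(\Delta v_{1,j}+v^p)=(\dot\rho_j-\bc_je_1)\cdot\nabla v_{2,j}+\ell_j-\bar\ell_j-\pd_x(F_j-\bar V_jv)+\sum_{k\ne j}S_k\,.
\end{gather}

Next we fix the weights. Let $\phi(s)=1-(1+e^{2as})^{-1/2}$. Then
$$\phi\simeq\min(e^{2as},1)\,,\quad\phi'\simeq\min(e^{2as},e^{-as})\,,\quad|\phi''|\le2a\phi'\,,\quad|\phi'''|\le4a^2\phi'\,.$$
With $s=x-x_j(t)$, put $\phi_j=\phi(s)$, $W_j=\phi'(s)^{1/2}$ and $\Gamma_j=e^{4a|z-\rho_j|}$. We have
\begin{equation}\label{eq:weights}
e^{-a|s|}\lesssim W_j\lesssim e^{as}\,,\qquad W_j^2\lesssim\phi_j\lesssim W_je^{as}\,,\qquad\phi_j\lesssim W_j^2(1+e^{as})\,.
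\end{equation}
Let $\sigma=\min\{\bc_1,\bc_2-\bc_1,\dots,\bc_N-\bc_{N-1}\}$ and
\begin{gather*}
Z_j(t)=\|W_jv_{1,j}\|_{H^1}^2\,,\qquad D_j(t)=Z_j+\|w_j\|_{X^2}^2\,,\qquad D=\sum_jD_j\,,\qquad E(t)=e^{-a(R+\sigma t/2)}\,,\\
\bM(T)=\sup_{0\le t\le T}\Bigl\{\|v\|+\sum_j\bigl(\|w_j\|_{H^1}+\|w_j\|_{X^1}+|c_j-\bc_j|\bigr)\Bigr\}\,.
\end{gather*}
By \eqref{eq:weights}, $\|W_jv\|_{H^1}^2\lesssim D_j$. Until the end of Section~\ref{sec:L2} we assume that $t\in[0,T]$, that $\eps\le1$, and that
\begin{equation}\label{eq:boot}
\bM(T)\le\delta
\end{equation}
for a sufficiently small $\delta$. The implicit constants do not depend on $T$ or $\delta$.

\begin{lemma}\label{lem:source}
We have
\begin{gather}
\label{eq:m}
|m_j|\lesssim Z_j^{1/2}\,,\qquad|m_j|+|\dot\rho_j-\bc_je_1|\lesssim\delta\,,\qquad x_{j+1}-x_j\ge R+\sigma t/2\,,\\
\label{eq:S1}
\|\Gamma_k(\ell_k-\bar\ell_k)\|+\|\Gamma_k(F_k-\bar V_kv)\|\lesssim\delta D_k^{1/2}+E\,,\\
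\label{eq:S2}
\|\Gamma_k\ell_k\|+\|\Gamma_kF_k\|\lesssim D_k^{1/2}+E\,.
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{eq:mod}, $|m_j|\lesssim\|W_jv_{1,j}\|\lesssim\|v\|+\|w_j\|$. This gives \eqref{eq:m}. Next,
\begin{equation}\label{eq:F}
|F_k-pU_k^{p-1}v|\lesssim U_k\Bigl(U_{<k}+\sum_{2\le q\le p-1}|v|^q\Bigr)\,.
\end{equation}
The sum is empty unless $d=1$, and then $q\le3$. By \eqref{eq:m} we have $\|\Gamma_kU_kU_{<k}\|\lesssim E$. By Claim~\ref{cl:GN} we have $\|\Gamma_kU_kv^q\|\lesssim\delta D_k^{1/2}$. Also $\Gamma_k|pU_k^{p-1}-\bar V_k|\lesssim\delta W_k$ and $\|\Gamma_k(\ell_k-\bar\ell_k)\|\lesssim\delta|m_k|$. This proves \eqref{eq:S1}. Since $\|\Gamma_k\bar\ell_k\|+\|\Gamma_k\bar V_kv\|\lesssim D_k^{1/2}$, we get \eqref{eq:S2}.
\end{proof}

\section{Estimates for $v_2$}\label{sec:v2}
The localized part is controlled by the local norm of $v_{1,j}$, with a gain of one derivative.

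\begin{lemma}\label{lem:v2}
For $1\le j\le N$,
$$\sup_{0\le t\le T}\bigl(\|w_j\|_{H^1}^2+\|w_j\|_{X^1}^2\bigr)+\int_0^TD_j\,dt\lesssim\int_0^TZ_j\,dt\,.$$
\end{lemma}
\begin{proof}
We have $\|\pd_x(V_{\bc_j}v_{1,j}^{-\rho_j})\|_X^2\lesssim Z_j$. Proposition~\ref{prop:linear}, applied to \eqref{eq:v2}, gives the bound for $\int D_j$.

Write \eqref{eq:w} as $\pd_tw_j=\mL^0_{\bc_j}w_j+g$. Then
$$\|e^{ax}g\|+\|e^{-ax}g\|\lesssim\|W_jv\|_{H^1}+|m_j|\lesssim D_j^{1/2}\,.$$
The operator $\mL^0_{\bc_j}$ is skew-symmetric on $H^1$ and dissipative on $X^1$. Therefore
$$\frac d{dt}\bigl(\|w_j\|_{H^1}^2+\|w_j\|_{X^1}^2\bigr)\lesssim\|w_j\|_{X^2}\bigl(\|e^{-ax}g\|+\|e^{ax}g\|\bigr)\lesssim D_j\,.$$
Integration in time completes the proof.
\end{proof}

\section{Virial estimates for $v_1$}\label{sec:v1}
\begin{lemma}\label{lem:v1}
For $1\le j\le N$,
$$\int_0^TZ_j\,dt\lesssim\eps^2+\sum_{k>j}\int_0^TD_k\,dt+(\delta+\eps)\int_0^TD\,dt\,.$$
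\end{lemma}
\begin{proof}
Fix $j$, and write $v_1=v_{1,j}$ and $v_2=v_{2,j}$. Multiplying \eqref{eq:v1} by $2\phi_jv_1$ and integrating, we get
$$\frac d{dt}\int\phi_jv_1^2+\int\Bigl\{\phi_j'\bigl(3(\pd_xv_1)^2+|\nabla_yv_1|^2\bigr)+(\dot x_j\phi_j'-\phi_j''')v_1^2\Bigr\}=2(I+II+III+IV)\,,$$
where
\begin{align*}
I&=\int(\phi_jv_1)_x\,v^p\,,& II&=\int\phi_jv_1\,(\dot\rho_j-\bc_je_1)\cdot\nabla v_2\,,\\
III&=\int\phi_jv_1(\ell_j-\bar\ell_j)+(\phi_jv_1)_x(F_j-\bar V_jv)\,,& IV&=\sum_{k\ne j}\int\phi_jv_1\ell_k+(\phi_jv_1)_xF_k\,.
\end{align*}
By \eqref{eq:m}, $\dot x_j\ge\bc_1/2=200a^2$. Hence the second integral on the left is at least $\nu Z_j$ for some $\nu>0$.

Substituting $v_1=v-v_2$, we have
$$I=\frac p{p+1}\int W_j^2v^{p+1}-\int(\phi_jv_2)_x\,v^p\,.$$
By the last inequality in \eqref{eq:weights} and by \eqref{eq:GN},
$$|I|\lesssim\bigl(\|v\|+\|w_j\|_{H^1}+\|w_j\|_{X^1}\bigr)\|W_j^2v^p\|\lesssim\delta D_j\,.$$
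By \eqref{eq:weights}, \eqref{eq:m} and \eqref{eq:S1},
$$|II|\lesssim\delta\|W_jv_1\|\,\|w_j\|_{X^1}\lesssim\delta D_j\,,\qquad|III|\lesssim\delta D_j+EZ_j^{1/2}\,.$$

By \eqref{eq:S2}, the $k$th term of $IV$ is bounded by a constant times $(D_k^{1/2}+E)Y_k$, where
$$Y_k=\bigl\|\Gamma_k^{-1}\phi_j(|v_1|+|\pd_xv_1|)\bigr\|\,.$$
If $k<j$, then $\Gamma_k^{-1}\phi_j\lesssim W_je^{a(x-x_j)}e^{-a(x-x_k)}\le EW_j$, so that $Y_k\lesssim EZ_j^{1/2}$. If $k>j$, we use $v_1=v-v_2$ and the bounds $\Gamma_k^{-1}\lesssim W_k$ and $\Gamma_k^{-1}\le Ee^{a(x-x_j)}$. They give $Y_k\lesssim D_k^{1/2}+ED_j^{1/2}$. Since $E\le\eps$,
$$|IV|\lesssim\sum_{k>j}D_k+\eps D+E^2\,.$$
We absorb $EZ_j^{1/2}$ by Young's inequality and integrate in time. The lemma follows because $v_1(0)=v_0$ and $\int_0^\infty E^2\,dt\lesssim\eps^2$.
\end{proof}

Lemmas~\ref{lem:v2} and \ref{lem:v1}, applied successively for $j=N,N-1,\dots,1$, give
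$$\int_0^TD\,dt\lesssim\eps^2+(\delta+\eps)\int_0^TD\,dt\,.$$
Hence, if $\delta$ and $\eps$ are small,
\begin{equation}\label{eq:D}
\int_0^TD\,dt+\sum_j\sup_{0\le t\le T}\bigl(\|w_j\|_{H^1}^2+\|w_j\|_{X^1}^2\bigr)\lesssim\eps^2\,.
\end{equation}

\section{The $L^2$ estimate and the speeds}\label{sec:L2}
So far $\dot c_j$ is only square integrable in time. As in \cite[Section~5]{Mi2}, we remove its linear part by a change of variables. Let
$$k_j(t)=\tfrac12\|Q_{c_j(t)}\|^2+\la v,U_j\ra\,.$$

\begin{lemma}\label{lem:L2}
We have $|\frac d{dt}\|v\|^2|\lesssim D+E^2$ and $|\dot k_j|\lesssim D+E$.
\end{lemma}
\begin{proof}
By \eqref{eq:v}, $\frac d{dt}\|v\|^2=2\sum_k(\la\ell_k,v\ra+\la F_k,v_x\ra)$. The first bound follows from \eqref{eq:S2}.

For the second one we use \eqref{eq:v} and the identities
$$\pd_tU_j=-c_j\pd_xU_j-\ell_j\,,\qquad(\Delta-c_j+pU_j^{p-1})\pd_xU_j=0\,.$$
They give
$$\dot k_j=\la v^p+F_j-pU_j^{p-1}v,\pd_xU_j\ra-\la v,\ell_j\ra+\sum_{k\ne j}\bigl(\la F_k,\pd_xU_j\ra+\la\ell_k,U_j\ra\bigr)\,.$$
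The first two terms are $O(D_j+E)$ by \eqref{eq:F}, Claim~\ref{cl:GN} and \eqref{eq:m}. For $k\ne j$ we have $\|\Gamma_k^{-1}U_j\|+\|\Gamma_k^{-1}\pd_xU_j\|\lesssim E$. So the sum is $O(D+E^2)$ by \eqref{eq:S2}.
\end{proof}

The next lemma is a version of the monotonicity of mass in \cite{MM,CMPS}.

\begin{lemma}\label{lem:mono}
Let $\beta>0$, $\theta_1<\sqrt3$ and $\chi(s)=1+\tanh(\sqrt\beta s/8)$. For $\vartheta\in\R^{d-1}$ with $|\vartheta|\le\theta_1$ and $s_0\in\R$, put
$$J(t)=\int\chi\bigl(x+\vartheta\cdot y-\tfrac\beta2t-s_0\bigr)\,v^2\,dz\,.$$
If $\delta$ is small depending on $\beta$ and $\theta_1$, then $\dot J\le C(D+E^2)$, where $C$ may depend on $\beta$.
\end{lemma}
\begin{proof}
By \eqref{eq:v},
\begin{align*}
\dot J={}&-\int\chi'\Bigl(3v_x^2+2v_x\,\vartheta\cdot\nabla_yv+|\nabla_yv|^2+\frac\beta2v^2\Bigr)+(1+|\vartheta|^2)\int\chi'''v^2\\
&+\frac{2p}{p+1}\int\chi'v^{p+1}+2\sum_k\int\chi vS_k\,.
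\end{align*}
The quadratic form in $\nabla v$ is positive definite because $|\vartheta|<\sqrt3$. Also $(1+|\vartheta|^2)|\chi'''|\le\beta\chi'/4$. By \eqref{eq:GN} with $W=\sqrt{\chi'}$, the term with $v^{p+1}$ is absorbed if $\|v\|$ is small. The last sum is $O(D+E^2)$ by \eqref{eq:S2}.
\end{proof}

\section{Proof of Theorem~\ref{thm:N}}\label{sec:proof}
We may assume that $\beta\le\bc_1/2$. Fix $\theta_1\in(\theta,\sqrt3)$, and fix $\delta$ so small that the preceding lemmas apply.

\emph{Smooth data.} Let $v_0$ be a Schwartz function and assume \eqref{eq:boot}. By \eqref{eq:D} and Lemma~\ref{lem:L2},
$$\|v(t)\|+|k_j(t)-k_j(0)|\lesssim\eps\quad\text{on $[0,T]$.}$$
Since $\frac d{dc}\|Q_c\|^2>0$, it follows that $|c_j(t)-\bc_j|\lesssim\eps$. Thus $\bM(T)\le C\eps\le\delta/2$ if $\eps_0$ is small. As $\bM$ is continuous and $\bM(0)=\|v_0\|$, the decomposition exists for all $t\ge0$, and
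\begin{equation}\label{eq:global}
\sup_{t\ge0}\Bigl\{\|v\|+\sum_j\bigl(|c_j-\bc_j|+|m_j|\bigr)\Bigr\}\lesssim\eps\,,\qquad\int_0^\infty\Bigl(D+\sum_j|m_j|^2\Bigr)dt\lesssim\eps^2\,.
\end{equation}

\emph{Data in $L^2$.} Choose Schwartz functions $v_0^n\to v_0$ in $L^2$ with $\|v_0^n\|\le\|v_0\|$. By \eqref{eq:global}, the parameters $c_j^n$ and $\rho_j^n$ are uniformly Lipschitz. Along a subsequence, they converge locally uniformly to Lipschitz functions $c_j$ and $\rho_j$, and the measures $(D^n+E)\,dt$ converge vaguely to a finite measure $\varkappa$ on $[0,\infty)$. By well-posedness, $v^n\to v:=u-\sum_jU_j$ in $C([0,T];L^2)$ for every $T$. The first bound in \eqref{eq:global} and the bound on $\|m_j\|_{L^2(0,\infty)}$ pass to the limit. Lemmas~\ref{lem:L2} and \ref{lem:mono} give
\begin{equation}\label{eq:tail}
J(t)\le J(t_0)+C\varkappa([t_0,\infty))\,,\qquad|k_j(t)-k_j(t_0)|\le C\varkappa([t_0,\infty))\qquad(t\ge t_0\ge0)\,.
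\end{equation}

\emph{Asymptotic behavior.} Fix $t_0$, $s_0$ and $\vartheta$. For large $t$, the weight in $J(t)$ is at least $1$ on the half-space $\{x+\vartheta\cdot y>\beta t\}$. By \eqref{eq:tail},
$$\limsup_{t\to\infty}\int_{x+\vartheta\cdot y>\beta t}v^2\,dz\le J(t_0)+C\varkappa([t_0,\infty))\,.$$
Letting $s_0\to\infty$ and then $t_0\to\infty$, we see that the left side is $0$. There is a finite set of vectors $\vartheta$ with $|\vartheta|\le\theta_1$ such that every $y$ satisfies $\vartheta\cdot y\ge\theta|y|$ for one of them. Hence $\|v(t)\|_{L^2(\Omega(t))}\to0$.

Since $\dot x_j\ge3\bc_1/4>\beta$, it follows that $\la v,U_j\ra\to0$. By \eqref{eq:tail}, $k_j(t)$ converges. Therefore $c_j(t)$ tends to a limit $c_j^+$, and $|c_j^+-\bc_j|\lesssim\eps$.

It remains to make the positions $C^1$. Put
$$\tilde\rho_j(t)=\int_t^{t+1}\rho_j(s)\,ds-\tfrac12c_j^+e_1\,.$$
Then
$$|\tilde\rho_j(t)-\rho_j(t)|+|\dot{\tilde\rho}_j(t)-c_j^+e_1|\le2\int_t^{t+1}\bigl(|m_j|+|c_j-c_j^+|\bigr)\,ds\,.$$
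The right side is $O(\eps)$ and tends to $0$ as $t\to\infty$. Since $(c,\rho)\mapsto Q_c^\rho\in L^2$ is Lipschitz for $c$ in compact sets, \eqref{OS} and \eqref{AS} hold with $\tilde\rho_j$ in place of $\rho_j$. This proves Theorem~\ref{thm:N}, and with it Theorem~\ref{thm:one}.\qed

\appendix
\section{Proof of Claim~\ref{cl:moment}}\label{sec:app}
Here $p=2$ and $d=2,3$. A prime denotes $d/dr$. Let $[f]=\|Q\|^{-2}\int_{\R^d}f$ and
$$I_k=[r^kQ^2]\,,\qquad J_k=[r^k(Q')^2]\,,\qquad K_k=[r^kQ^3]\,,\qquad q_k=[Q^k]\,.$$

Multiplying $\Delta Q=Q-Q^2$ by $r^kQ$ and by $r^{k+1}Q'$, we obtain for $k=0,2,4$
$$J_k+I_k-K_k=\tfrac12k(k+d-2)I_{k-2}\,,\qquad(k+2-d)J_k=(k+d)\bigl(I_k-\tfrac23K_k\bigr)\,.$$
The right side of the first identity is $0$ for $k=0$. We solve these identities in terms of $I:=I_2$ and $K_4$:
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccc}
d&J_0&K_0&J_2&K_2&I_4\\ \hline
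2&\frac12&\frac32&\frac{2I+8}7&\frac{9I-6}7&\frac45K_4+\frac{16}5I\\
3&1&2&\frac{5I+30}{13}&\frac{18I-9}{13}&\frac{23}{30}K_4+3I
\end{array}
$$

Next we draw one inequality from \eqref{eq:Wei}. Given a real $g$, apply \eqref{eq:Wei} to $g-s\Lambda Q$ with $s=\la g,Q\ra/\la\Lambda Q,Q\ra$. Since $L\Lambda Q=-Q$, this gives
$$\la Lg,g\ra+\frac{\la g,Q\ra^2}{\la\Lambda Q,Q\ra}\ge0\,.$$
We have $\la\Lambda Q,Q\ra=(1-d/4)\|Q\|^2$ and $\la L(hQ),hQ\ra=\int|\nabla h|^2Q^2-\int h^2Q^3$. Taking $g=hQ$, we get
\begin{equation}\label{eq:test}
[h^2Q^3]\le[|\nabla h|^2Q^2]+\frac4{4-d}[hQ^2]^2\,.
\end{equation}

\emph{The norm of $A$.} Multiplying the equation for $Q$ by $Q^3$ gives $3[Q^2|\nabla Q|^2]=q_5-q_4$. By the Schwarz inequality, $q_5\ge q_4^2/K_0$. Thus \eqref{eq:test} with $h=Q-(d-2)$ yields
$$\tfrac49q_4^2+\tfrac13q_4\le\tfrac92\quad(d=2)\,,\qquad q_4^2-5q_4\le6\quad(d=3)\,.$$
So $q_4<3$ if $d=2$, and $q_4\le6$ if $d=3$. Since $[A^2]=q_4-2K_0+1$,
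\begin{equation}\label{eq:A}
[A^2]<1\quad(d=2)\,,\qquad[A^2]\le3\quad(d=3)\,.
\end{equation}

\emph{The norm of $B$.} The choice $h=x$ in \eqref{eq:test} gives $K_2\le d$. Moreover $d/2=-[rQQ']\le(IJ_0)^{1/2}$. Hence
\begin{equation}\label{eq:I}
2\le I\le\tfrac{20}9\quad(d=2)\,,\qquad\tfrac94\le I\le\tfrac83\quad(d=3)\,.
\end{equation}
The choice $h=r^2-4$ gives
$$K_4\le8K_2-16K_0+4I+\frac4{4-d}(I-4)^2\,.$$
Since $B'=-rQ-2Q'$, we have $[(rB')^2]=I_4-2(d+2)I+4J_2$. By the table,
$$[(rB')^2]\le\frac{56I^2-176I+192}{35}\quad(d=2)\,,\qquad[(rB')^2]\le\frac{598I^2-3595I+5756}{195}\quad(d=3)\,.$$
Both bounds are convex in $I$. At the two end points in \eqref{eq:I}, the numerator is at most $64$ and $78$ for $d=2$, and at most $695$ and $422$ for $d=3$. So $[(rB')^2]\le4$ in both cases. From $d[B^2]=-2[rBB']$ and the Schwarz inequality,
\begin{equation}\label{eq:B}
[B^2]\le\frac4{d^2}[(rB')^2]\le\frac{16}{d^2}\,.
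\end{equation}

\emph{Conclusion.} Since $A=-\Delta Q$, we have $[AB]=[Q'B']=d/2-2J_0$. This equals $0$ for $d=2$ and $-1/2$ for $d=3$. By \eqref{eq:A} and \eqref{eq:B}, the quantity $[A^2]^{1/2}[B^2]^{1/2}+[AB]$ is less than $2$ for $d=2$, and it is at most $4/\sqrt3-1/2<2$ for $d=3$.\qed

\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, Ann. Scuola Norm. Sup. Pisa 2 (1975).
\bibitem{AMV} M. A. Alejo, C. Mu\~noz and L. Vega, The Gardner equation and the $L^2$-stability of the $N$-soliton solution of the Korteweg--de Vries equation, Trans. Amer. Math. Soc. 365 (2013).
\bibitem{BKV} R. Badreddine, R. Killip and M. Vi\c san, Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$, arXiv:2606.12951.
\bibitem{Bo} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations II, Geom. Funct. Anal. 3 (1993).
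\bibitem{BK} T. Buckmaster and H. Koch, The Korteweg--de Vries equation at $H^{-1}$ regularity, Ann. Inst. H. Poincar\'e C 32 (2015).
\bibitem{CMPS} R. C\^ote, C. Mu\~noz, D. Pilod and G. Simpson, Asymptotic stability of high-dimensional Zakharov--Kuznetsov solitons, Arch. Ration. Mech. Anal. 220 (2016).
\bibitem{CDM} S. Cuccagna, D. Del Santo and M. Maeda, The virial--Kato method and the asymptotic stability of solitons of the generalized Benjamin, Bona and Mahony equation, arXiv:2610.41549.
\bibitem{dB} A. de Bouard, Stability and instability of some nonlinear dispersive solitary waves in higher dimension, Proc. Roy. Soc. Edinburgh A 126 (1996).
\bibitem{FHRY} L. G. Farah, J. Holmer, S. Roudenko and K. Yang, Asymptotic stability of solitary waves of the 3D quadratic Zakharov--Kuznetsov equation, Amer. J. Math. 145 (2023).
\bibitem{Gr} A. Gr\"unrock, A bilinear Airy-estimate with application to gKdV-3, Differential Integral Equations 18 (2005).
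\bibitem{HKV} B. Harrop-Griffiths, R. Killip and M. Vi\c san, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$, Forum Math. Pi 12 (2024).
\bibitem{HK} S. Herr and S. Kinoshita, Subcritical well-posedness results for the Zakharov--Kuznetsov equation in dimension three and higher, Ann. Inst. Fourier 73 (2023).
\bibitem{HR} J. Holmer and S. Roudenko, Spectral property for the 2D Zakharov--Kuznetsov equation, arXiv:2605.27341.
\bibitem{KV} R. Killip and M. Vi\c san, Orbital stability of KdV multisolitons in $H^{-1}$, Comm. Math. Phys. 389 (2022).
\bibitem{Ki} S. Kinoshita, Global well-posedness for the Cauchy problem of the Zakharov--Kuznetsov equation in 2D, Ann. Inst. H. Poincar\'e C 38 (2021).
\bibitem{KM} H. Koch and J. L. Marzuola, Small data scattering and soliton stability in $\dot H^{-1/6}$ for the quartic KdV equation, Anal. PDE 5 (2012).
\bibitem{KT} H. Koch and D. Tataru, Multisolitons for the cubic NLS in 1-d and their stability, Publ. Math. Inst. Hautes \'Etudes Sci. (2024).
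\bibitem{Kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$, Arch. Ration. Mech. Anal. 105 (1989).
\bibitem{Ma} Y. Martel, Linear problems related to asymptotic stability of solitons of the generalized KdV equations, SIAM J. Math. Anal. 38 (2006).
\bibitem{MM} Y. Martel and F. Merle, Asymptotic stability of solitons of the subcritical gKdV equations revisited, Nonlinearity 18 (2005).
\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations, Comm. Math. Phys. 231 (2002).
\bibitem{MV} F. Merle and L. Vega, $L^2$ stability of solitons for KdV equation, Int. Math. Res. Not. (2003).
\bibitem{Mi1} T. Mizumachi, Asymptotic stability of lattice solitons in the energy space, Comm. Math. Phys. 288 (2009).
\bibitem{Mi2} T. Mizumachi, Stability of line solitons for the KP-II equation in $\R^2$, II, Proc. Roy. Soc. Edinburgh A 148 (2018); arXiv:1512.08334.
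\bibitem{MT} T. Mizumachi and N. Tzvetkov, $L^2$-stability of solitary waves for the KdV equation via Pego and Weinstein's method, RIMS K\^oky\^uroku Bessatsu B49 (2014).
\bibitem{PW} R. L. Pego and M. I. Weinstein, Asymptotic stability of solitary waves, Comm. Math. Phys. 164 (1994).
\bibitem{PV} D. Pilod and F. Valet, Asymptotic stability of a finite sum of solitary waves for the Zakharov--Kuznetsov equation, Nonlinearity 37 (2024).
\bibitem{Tao} T. Tao, Scattering for the quartic generalised Korteweg--de Vries equation, J. Differential Equations 232 (2007).
\bibitem{We} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985).
\bibitem{ZK} V. E. Zakharov and E. A. Kuznetsov, Three-dimensional solitons, Sov. Phys. JETP 39 (1974).
\end{thebibliography}
\end{document}
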